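\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title{Least favourable priors for normal mixtures: the $4/3$ law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the exact minimax problem for the class of normal location mixtures with mixing distribution on $[-A,A]$. Under Kullback--Leibler loss, the least favourable prior is the capacity-achieving input of the amplitude-constrained Gaussian channel. It has been known since 1971 to be discrete, and its number of atoms was known to lie between constant multiples of $A\sqrt{\log A}$ and $A^2$. We prove that this number is asymptotic to $(81/(128\pi^2))^{1/3}A^{4/3}$, which confirms a conjectured exponent. We also find the local spacing of the atoms and the rate at which the minimax density becomes flat. The same law holds under squared error loss and, after rescaling, under Hellinger loss.
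\end{abstract}

\section{Introduction}

This paper determines the number and the spacing of the atoms in the least favourable prior for normal location mixtures on a long interval. The lower bound on the number comes from a weighted identity in the complex plane. The upper bound comes from counting sign changes against a random family of comparison mixtures. The two methods give the same constant.

Write $\phi$ for the standard normal density, let $I=[-A,A]$, and put
\[
\FF_A=\Bigl\{f:\ f(x)=\phi\star\Pi(x)=\int\phi(x-\theta)\dd\Pi(\theta),\ \Pi\text{ a probability measure on }I\Bigr\}.
\]
We consider the problem
\begin{equation}\label{minimax}
\inf_q\ \sup_{f\in\FF_A}d(f,q),
\end{equation}
where $q$ ranges over densities. The loss $d$ is the Kullback--Leibler loss $\int f\log(f/q)$, the squared error loss $\int(f-q)^2$, or the Hellinger loss $\int(\sqrt f-\sqrt q)^2$. Each loss is convex in $f$, so the supremum may be restricted to the densities $\phi(\cdot-\theta)$. A prior $\Pi$ on $I$ is \emph{least favourable} if it maximizes the Bayes risk $\inf_q\int d(\phi(\cdot-\theta),q)\dd\Pi(\theta)$. With $f=\phi\star\Pi$, the three Bayes risks are
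\[
\int\phi\log\phi-\int f\log f,\qquad \|\phi\|_2^2-\|f\|_2^2,\qquad 2-2\|\sqrt\phi\star\Pi\|_2 .
\]
By compactness and strict convexity, each loss has exactly one least favourable prior $\Pi_A$, which is therefore symmetric. Under the first two losses, $\phi\star\Pi_A$ is the density that solves \eqref{minimax}. Let $K(A)$ be the number of support points of $\Pi_A$.

\begin{theorem}\label{main}
Under Kullback--Leibler loss and under squared error loss,
\[
\lim_{A\to\infty}\frac{K(A)}{A^{4/3}}=\kappa:=\Bigl(\frac{81}{128\pi^2}\Bigr)^{1/3}\approx0.400 .
\]
Under Hellinger loss the limit is $2^{-2/3}\kappa$.
\end{theorem}

The \emph{rates} for estimating a normal mixture from $n$ observations are now largely understood. Kim \cite{kim} found the rate $\sqrt{\log n}/n$ under squared error loss, and a lower bound $(\log n)/n$ under Hellinger loss for sub-Gaussian mixing distributions. Hundrieser and Manole \cite{hm} matched the latter bound, Wang and Li \cite{wl} treated higher dimensions, and Chen and Wu \cite{cw} settled the bounded case. Lower bounds such as Kim's use priors chosen for convenience, which suffices for a rate but does not describe the prior that is really least favourable. Kim closes by pointing to the predictive Bayes mixtures of Yang and Barron \cite{yb}. Under Kullback--Leibler loss, \eqref{minimax} asks for the best such mixture for one observation from $\FF_A$. By sufficiency, \eqref{minimax} with $A=a\sqrt n$ also gives the best one for $n$ observations from $N(\theta,1)$ with $|\theta|\le a$. In that problem Jeffreys' prior is asymptotically least favourable \cite{cb}, and Theorem \ref{main} shows that the exact least favourable prior has $(\kappa+o(1))a^{4/3}n^{2/3}$ atoms.

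Under Kullback--Leibler loss, the value of \eqref{minimax} is also the capacity of the Gaussian channel with peak amplitude $A$, and $\Pi_A$ is the optimal input. Smith \cite{smith} proved that $K(A)$ is finite, and its growth has been an open question since. The best earlier bounds that we know are the following. The upper one is due to Dytso, Yagli, Poor and Shamai, and the lower one to Wang, Barletta and Dytso.

\begin{theorem}[\cite{dyps,wbd}]
Under Kullback--Leibler loss there are constants $c,C>0$ such that $cA\sqrt{\log A}\le K(A)\le CA^2$ for all large $A$.
\end{theorem}

The exponent $4/3$ was found numerically by Mattingly, Transtrum, Abbott and Machta \cite{mtam}, in the form of a capacity that grows like $\frac34\log K(A)$. Abbott and Machta \cite{am} supported it by a nonrigorous continuum calculation. Since the capacity is $\log(2A/\sqrt{2\pi e})+o(1)$, Theorem \ref{main} proves their law.

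Our second result describes the solution locally. Let $\theta_1<\dots<\theta_K$ be the atoms of $\Pi_A$, let $h_k=\theta_{k+1}-\theta_k$ be the lengths of the gaps, and define
\[
\Xi(D)=(3\pi D/2)^{1/3}.
\]

\begin{theorem}\label{local}
Take Kullback--Leibler or squared error loss, and fix $\varepsilon\in(0,1/2)$. The following hold as $A\to\infty$, uniformly in $D\in[\varepsilon A,(1-\varepsilon)A]$.
\begin{enumerate}
\item[(i)] A gap containing $-A+D$ has length $(1+o(1))\,2\pi/\Xi(D)$.
\item[(ii)] For a number $N=2A+O(1)$ that does not depend on $D$,
\[
\sup_{|x|\le A-D}\bigl|N\,\phi\star\Pi_A(x)-1\bigr|=\exp\bigl\{-(\tfrac12+o(1))\,\Xi(D)^2\bigr\}.
\]
\item[(iii)] For large $A$, we have $h_2>h_3>\dots>h_m$, where $m=\lceil K/2\rceil-1$.
\end{enumerate}
\end{theorem}

Because $\sqrt\phi$ is proportional to the $N(0,2)$ density, the Hellinger problem on $[-A,A]$ is a rescaling of the squared error problem on $[-A/\sqrt2,A/\sqrt2]$. So we only treat the first two losses, and we treat them together. For Kullback--Leibler loss put $\psi(t)=\log t$ and $N=\exp(-\int f\log f)$. For squared error loss put $\psi(t)=t-1$ and $N=1/\int f^2$. Here $f=\phi\star\Pi_A$. For a positive measure $\mu'$ define
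\[
U_{\mu'}=\phi\star\psi(\phi\star\mu'),
\]
and set $\mu=N\Pi_A$ and $U=U_\mu$. Differentiating the Bayes risk in the direction of a point mass gives the usual optimality conditions (see \cite{smith} for the first loss):
\begin{equation}\label{kkt}
U\ge0\ \text{ on }I,\qquad U=0\ \text{ on }\supp\mu .
\end{equation}
In particular, $U$ has a zero of multiplicity at least two at each atom interior to $I$.

A signed measure has \emph{at most $s$ sign changes} if $\rr$ splits into $s+1$ intervals, possibly single points, on each of which the measure has one sign. The next lemma follows from the variation diminishing property of the normal kernel \cite{karlin}. We prove it in the Appendix.

\begin{lemma}\label{compare}
Let $\mu'\ne\mu$ be a nonzero positive measure with $\sup_x\mu'([x,x+1])<\infty$. If $\mu-\mu'$ has at most $s$ sign changes, then $U-U_{\mu'}$ has at most $s$ real zeros, counted with multiplicity.
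\end{lemma}

\begin{remark}\label{heuristic}
The following heuristic explains the constant and is not used in the proofs. Suppose that the atoms solve $\Phi(\theta)\in2\pi\zz$ and have masses $2\pi/\xi(\theta)$, where $\xi=\Phi'$ is large and varies slowly. By Poisson summation the measure is $\sum_je^{ij\Phi}$. Two convolutions with $\phi$ turn $e^{i\Phi}$ into about $\exp(i\Phi-\xi^2-ip)$, where $p=2\xi^2\xi'$. The minima of $U$ must fall on the atoms, so $p$ must be an odd multiple of $\pi$. The choice $|p|=\pi$ gives $\xi=\Xi(D)$ at distance $D$ from an endpoint. In effect, Section \ref{seclower} excludes $|p|<\pi$ and Section \ref{secupper} excludes $|p|>\pi$.
\end{remark}

\begin{remark}
Several ideas come from earlier work. Sign changes were first counted for this problem in \cite{dyps}, in what amounts to Lemma \ref{compare} with $\mu'$ equal to Lebesgue measure. The principle that a flat mixture needs many atoms underlies \cite{wbd}. Slowly varying lattices appear in the calculation of \cite{am}. Our weighted estimate is in the spirit of Agmon \cite{agmon}, and our comparison of $\mu$ with its translates recalls Aubry and Le Daeron \cite{aubry}.
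\end{remark}

\section{Proof of the lower bound}\label{seclower}

We write $\phi_t$ for the $N(0,t)$ density, $Z$ for a standard normal variable, and $z=x+iy$ for a complex variable. The letters $c$ and $C$ denote positive constants, which may depend on a parameter $\eta$ when one has been fixed, but never on $A$. Let $\nu$ be $\mu$ minus Lebesgue measure on $\rr$, and put
\[
F=\phi\star\mu,\qquad g=F-1=\phi\star\nu,\qquad L=\psi(F),\qquad u=\phi\star g=\phi_2\star\nu .
\]
Thus $U=\phi\star L$. Both $U$ and $u$ are entire, and we often use
\begin{equation}\label{growth}
|\phi_t\star f(z)|\le e^{y^2/(2t)}\,\phi_t\star|f|(x).
\end{equation}
The proofs of Lemmas \ref{apriori}--\ref{start} are in the Appendix.

\begin{lemma}\label{apriori}
For $A\ge1$, every unit interval has $\mu$-mass at most $C$, and every $h_k$ is at most $C$. Moreover $F\le C$ on $\rr$, $F\ge c$ on $I$, and $|L(x)|\le C(1+\dist(x,I)^2)$. Finally, $K\le CA^2$, $\theta_1=-A$ and $\theta_K=A$.
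\end{lemma}

\subsection{Ideas in the proof that the minimax density is flat}

Let $W\ge0$ be a smooth weight concentrated in the interior of $I$. By \eqref{kkt}, the integral of $(W'U)'$ against $\nu$ vanishes, and that of $WU$ is nonpositive. Since $U\approx u$, both integrals are nearly quadratic in $\nu$. The reproducing formula of the Bargmann space \cite{bargmann} expresses them through the square of
\[
V(z)=|u(z)|e^{-y^2/2}.
\]

\begin{lemma}\label{reproduce}
If $f$ is entire and $\iint|f(z)|(1+|y|)e^{-3y^2/4}\dd x\dd y<\infty$, then
\[
\int f\dd\nu=\frac1{\sqrt\pi}\iint f(z)\overline{u(z)}e^{-y^2}\dd x\dd y,\qquad
\int f'\dd\nu=\frac1{\sqrt\pi}\iint(-iy)f(z)\overline{u(z)}e^{-y^2}\dd x\dd y .
\]
\end{lemma}

The variable $y$ acts as a frequency. The next lemma says that, when $g$ has size $e^{-M/2}$, frequencies much above $\sqrt M$ can be ignored.

\begin{lemma}\label{Vbound}
We always have $V(z)\le Ce^{-y^2/4}$. If $M\ge1$ and $|g|\le e^{-M/2}$ on $[x-2M,x+2M]$, then $V(z)\le Ce^{-M/2}$ for all $y$, and
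\[
V(z)\le C\exp\bigl\{-M/2-(|y|-\sqrt M)^2/2\bigr\}\qquad\text{for }\sqrt M\le|y|\le2\sqrt M .
\]
\end{lemma}

We need a weight that decays exponentially and makes the quadratic form positive. The threshold $\pi$ in the following lemma is the source of the constant in the lower bound.

\begin{lemma}\label{weight}
For each $\eta\in(0,1)$ there are $\epsilon,R,c>0$ such that $w(\zeta)=\int e^{-|t|}\phi_{R^2}(\zeta-t)\dd t$ satisfies
\[
\re\{\epsilon w(\rho+is)-is\,w'(\rho+is)\}\ge c\,e^{-|\rho|}\qquad\text{for }\rho\in\rr,\ |s|\le\pi-\eta .
\]
\end{lemma}

We also need a qualitative bound from which to start.

\begin{lemma}\label{start}
For each $M$ there is $D$, not depending on $A$, such that $|g(x)|\le e^{-M/2}$ whenever $|x|\le A-D$.
\end{lemma}

The main step improves a bound on $g$ by moving further into the interval.

\begin{lemma}\label{improve}
Fix $\eta\in(0,1/2)$, let $M$ be sufficiently large, and put
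\[
\Omega=(1+\eta)\sqrt M,\qquad a=(\pi-\eta)/\Omega,\qquad \ell=\eta^2M/a .
\]
Suppose that $J=[x_0-(1+\eta)\ell,\,x_0+(1+\eta)\ell]\subset I$ and that $|g|\le e^{-M/2}$ on $J$. Then
\[
g(x_0)^2\le\exp\{-M-(1-2\eta)\eta^2M\}.
\]
\end{lemma}

\begin{proof}
Translate so that $x_0=0$, and note that $\ell$ has order $M^{3/2}$. Call a quantity \emph{negligible} if it is $O(M^C\exp\{-M-(1-\eta)\eta^2M\})$. With $\epsilon$ and $R$ from Lemma \ref{weight}, define
\[
W(z)=\int_{|t|\le a\ell}e^{-|t|}\phi_{R^2}(az-t)\dd t,\qquad P(z)=\epsilon W(z)-iyW'(z).
\]
Then $W>0$ on $\rr$. With $\ell_1=(1+\eta/2)\ell$, Gaussian tail bounds give
\begin{equation}\label{Wbound}
|W(z)|+|W'(z)|\le Ce^{Cy^2/M}\times
\begin{cases}e^{-a|x|},&|x|\le\ell_1,\\ e^{-cx^2/M},&|x|>\ell_1.\end{cases}
\end{equation}
In the second case $x^2/M\ge cM^2$. On the box $B=\{|x|\le(1-\eta)\ell,\ |y|\le\Omega\}$, the truncation of the integral changes $P$ by only $O(e^{-cM^2})$, while $e^{-a|x|}\ge e^{-M}$. Lemma \ref{weight} with $\rho=ax$ and $s=ay$ therefore gives
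\begin{equation}\label{coercive}
\re P(z)\ge ce^{-a|x|}\qquad\text{on }B .
\end{equation}

Let $f=\epsilon WU+(W'U)'$. This function vanishes at every interior atom. At the two end atoms it equals $W'U'$, which is $O(e^{-cM^2})$ by \eqref{Wbound}. Also $\int f\dd x=\epsilon\int WU\dd x\ge-Ce^{-cM^2}$, because $U\ge0$ on $J$. Hence $\int f\dd\nu\le Ce^{-cM^2}$. Lemma \ref{reproduce}, applied to $WU$ and $W'U$, turns this into
\begin{equation}\label{form}
\re\iint P(z)U(z)\overline{u(z)}e^{-y^2}\dd x\dd y\le Ce^{-cM^2}.
\end{equation}

We now discard everything in \eqref{form} except the integral of $\re P\cdot V^2$ over $B$. By \eqref{growth}, $|U(z)|e^{-y^2/2}\le C(1+x^2)$ everywhere. Since $|L-g|\le Cg^2$ on $J$, for $|x|\le\ell_1$ we have the better bounds
\[
|U(z)|e^{-y^2/2}\le Ce^{-M/2},\qquad |U(z)-u(z)|e^{-y^2/2}\le Ce^{-M},
\]
and all of Lemma \ref{Vbound} applies. The region $|x|>\ell_1$ is negligible by \eqref{Wbound} and $V\le Ce^{-y^2/4}$. The region $|x|\le\ell_1$, $|y|>2\sqrt M$ contributes $O(M^Ce^{-3M/2})$. On the remaining rectangle, replacing $U$ by $u$ costs $O(M^Ce^{-3M/2})$, and the integrand becomes $PV^2$. Where $|y|>\Omega$, we have $V^2\le Ce^{-M-\eta^2M}$. Where $|x|>(1-\eta)\ell$, we have $V^2\le Ce^{-M}$ and $|P|\le M^Ce^{-(1-\eta)\eta^2M}$. All these contributions are negligible. By \eqref{coercive}, so is
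\[
\iint_Be^{-a|x|}V(z)^2\dd x\dd y .
\]

Finally, Lemma \ref{reproduce} with $f=\phi$ gives $|g(0)|\le\iint\phi(x)V(z)\dd x\dd y$. Use the Cauchy--Schwarz inequality on $B$ and Lemma \ref{Vbound} outside $B$. This shows that $g(0)^2$ is negligible, which gives the claim for large $M$.
\end{proof}

\begin{proposition}\label{flat}
For each $\eta>0$ there is $D_\eta$ such that
\[
|g(x)|\le\exp\{-\tfrac12(1-\eta)\,\Xi(A-|x|)^2\}\qquad\text{whenever }|x|\le A-D_\eta .
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{improve} with a small parameter $\tau$ in place of $\eta$, and put $r=(1-2\tau)\tau^2$. Take $M_0$ large enough for that lemma, and take the corresponding $D_0$ from Lemma \ref{start}. Define
\[
M_j=(1+r)^jM_0,\qquad D_{j+1}=D_j+\frac{(1+\tau)^2\tau^2}{\pi-\tau}M_j^{3/2}.
\]
By induction, $|g(x)|\le e^{-M_j/2}$ for $|x|\le A-D_j$. Summing the geometric series,
\[
\lim_{j\to\infty}\frac{D_j}{M_j^{3/2}}=\frac{(1+\tau)^2\tau^2}{(\pi-\tau)\{(1+r)^{3/2}-1\}}.
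\]
As $\tau\to0$, this limit tends to $2/(3\pi)$ and the ratio $M_{j+1}/M_j$ tends to $1$. A sufficiently small $\tau$ therefore gives the claim.
\end{proof}

\subsection{From flatness to short gaps}

The next proof uses a band-limited test function of Beurling--Selberg type (see \cite{vaaler}).

\begin{lemma}\label{gap}
Fix $\eta\in(0,1)$ and let $M$ be sufficiently large. If $|g|\le e^{-M/2}$ on $[x_0-4M,x_0+4M]$, then $\mu$ has an atom within distance $(\pi+\eta)/\{(1-\eta)\sqrt M\}$ of $x_0$.
\end{lemma}

\begin{proof}
Take $x_0=0$ and $\Omega=(1-\eta)\sqrt M$. The entire function
\[
k(t)=\cos^2(t/2)\,\frac{(\pi+\eta)^2-t^2}{(\pi^2-t^2)^2}
\]
is integrable on $\rr$, is nonpositive for real $|t|\ge\pi+\eta$, and satisfies $|k(t)|\le Ce^{|\im t|}$. The function $\cos^2(t/2)/(\pi^2-t^2)$ is integrable, has exponential type one and vanishes on $\pi+2\pi\zz$, so its integral is zero by Poisson summation. Hence $\int k>0$.

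Let $f(z)=k(\Omega z)e^{-z^2/M}$. If there is no atom as claimed, then $\int f\dd\mu\le0$. Since $\Omega\int f\dd x\to\int k$ as $M\to\infty$, it follows that $|\int f\dd\nu|\ge c/\Omega$. On the other hand, $V\le Ce^{-M/2}$ for $|x|\le2M$ and $V\le C$ elsewhere. So Lemma \ref{reproduce} gives
\[
\Bigl|\int f\dd\nu\Bigr|\le C\iint e^{\Omega|y|-y^2/2+y^2/M-x^2/M}\,V(z)\dd x\dd y\le C\sqrt M\,e^{(\Omega^2-M)/2}.
\]
This is a contradiction for large $M$.
\end{proof}

Apply Lemma \ref{gap} at the midpoint of a gap, with $M$ supplied by Proposition \ref{flat}. Since the gaps are bounded, we obtain
\begin{equation}\label{gapupper}
h_k\le(1+o(1))\frac{2\pi}{\Xi(A-|\theta_k|)}\qquad\text{as }A-|\theta_k|\to\infty,
\end{equation}
uniformly in $A$ and $k$. Summing over the gaps gives the lower bound in Theorem \ref{main}:
\begin{equation}\label{lower}
K\ge(1-o(1))\,\frac{2}{2\pi}\int_0^A\Xi(D)\dd D=(\kappa-o(1))A^{4/3}.
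\end{equation}

\section{Proof of the upper bound}\label{secupper}

We compare $\mu$ with measures of the form described in Remark \ref{heuristic}, for which $p$ falls from $\pi+\eta$ to $-\pi-\eta$. Near the places where $p$ falls, the minima of the comparison function $U_{\mu'}$ are slightly denser than the atoms of $\mu'$. If $\mu$ had short gaps there, this surplus would create more zeros than Lemma \ref{compare} allows. We average over a random phase, so that we need not know where the atoms of $\mu$ lie relative to those of $\mu'$.

\subsection{The comparison measures}

Fix $\eta\in(0,1)$. Put $\lambda=A^{1/3}$ and $\delta=\lambda^{-40}$, and for $b\in[0,A]$ define
\[
\xi_b=\bigl\{\tfrac32(\pi+\eta)\bigl((1+2\eta)A-b\bigr)\bigr\}^{1/3},\qquad
\rho_b(x)=(\pi+\eta)\{\phi_A(x-b)+\phi_A(x+b)\}.
\]

\begin{lemma}\label{barrier}
For large $A$ and each $b\in[0,A]$, there are smooth increasing bijections $\Phi,\Theta$ of $\rr$, a function $\AAA\ge\exp(-C\lambda^2)$, and positive measures $\mu_\alpha$ for $\alpha\in[0,2\pi)$, with the following properties. The errors are uniform in $b$, $\alpha$ and $x$ as $A\to\infty$.
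\begin{enumerate}
\item[(i)] $\mu_\alpha$ is carried by $\{t:\Phi(t)\in\alpha+2\pi\zz\}$ and has bounded mass on unit intervals.
\item[(ii)] $U_{\mu_\alpha}(x)=\AAA(x)\{1-2\delta+\cos(\Theta(x)-\alpha)+o(\delta)\}$.
\item[(iii)] $\max(\Phi',\Theta')\le(1+o(1))\xi_b$, and $\int_I|\Theta'-\Phi'-\rho_b|\dd x=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The phase.} Let $H=\phi_A\star H_0$, where
\[
H_0(x)=\tfrac32(\pi+\eta)\max\bigl\{\eta A,\ (1+2\eta)A-\max(|x|,b)\bigr\}.
\]
The corners of $H_0$ are $\pm b$ and $\pm(1+\eta)A$. Put $\sigma=A^{1/2}$ and
\[
\omega(x)=\lambda^{-2}+\frac\lambda\sigma\sum_{\text{corners }t}e^{-|x-t|/\sigma}.
\]
On the strip $|y|\le\sigma$ we have $|H'|\le C$ and $H(z)=H(x)+O(\sigma)$, and $H(x)$ has order $A$. So $\xi=H^{1/3}$ is analytic there, and
\begin{equation}\label{xibounds}
c\lambda\le\re\xi\le|\xi|\le C\lambda,\qquad|\xi'|\le C\lambda^{-2},\qquad\lambda^3|\xi''(z)|\le C\omega(x).
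\end{equation}
On $\rr$ we have $\xi\le\xi_b$. Define $\Phi(z)=\int_0^z\xi$ and $p=2\xi^2\xi'=\frac23H'$. Then $p$ is bounded on the strip, and
\begin{equation}\label{pprime}
-p'(x)=\rho_b(x)-(\pi+\eta)\{\phi_A(x-(1+\eta)A)+\phi_A(x+(1+\eta)A)\}.
\end{equation}
Two consequences of \eqref{xibounds} are used repeatedly. Within the strip, and for real $x$ and $s$,
\begin{equation}\label{slow}
|\xi(z+h)^2-\xi(z)^2|\le C|h|/\lambda,\qquad \im\Phi(s+i\xi(x))=\xi(x)^2+O(1+|s-x|/\lambda).
\end{equation}

\emph{The first harmonic.} For $t\in\{1,2\}$ and $|y|\le\sigma/2$, let $G_t=\phi_t\star e^{i\Phi}$. Put $R(z,h)=\Phi(z+h)-\Phi(z)-\xi(z)h$. Shifting the contour of integration by $it\xi(z)$ gives
\[
G_t(z)=e^{i\Phi(z)-t\xi(z)^2/2}a_t(z),\qquad a_t(z)=\ee\exp\bigl\{iR\bigl(z,\,it\xi(z)+\sqrt t\,Z\bigr)\bigr\}.
\]
The exponent inside the expectation is $O(1+Z^2/\lambda^2)$. So $|a_t|\le C$, and the event $|Z|>\lambda$ contributes $O(e^{-\lambda^2/4})$. For $t=2$ and $|Z|\le\lambda$, Taylor's formula and \eqref{xibounds} give
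\[
iR=-ip-2\sqrt2\,\xi\xi'Z+i\xi'Z^2+O(\omega(x)).
\]
The term linear in $Z$ is $O(|Z|/\lambda)$ and has mean zero. Therefore $a_2=e^{-ip+r}$ for an analytic function $r$ with $|r(z)|\le C\omega(x)$. Cauchy's estimate gives $|r'(x)|\le C\omega(x)/\sigma$ on $\rr$, and hence
\[
\int_I|r'|\dd x\le C\lambda/\sigma=o(1).
\]
On $\rr$, define $\Theta=\Phi-p+\im r$ and $\AAA=2\exp(-\xi^2+\re r)$, so that $2G_2=\AAA e^{i\Theta}$. Property (iii) now follows from \eqref{pprime}.

\emph{The masses.} Let $\gamma=-\psi''(1)\in\{0,1\}$, and on $\rr$ put
\[
Q=(1-2\delta)\AAA+\gamma\,\phi\star|G_1|^2 .
\]
On $\rr$ we have $|G_1|^2=e^{-\xi^2}|a_1|^2$. The functions $|a_1|^2$ and $\re r$ extend analytically by reflection. With \eqref{slow}, this shows that $Q$ extends analytically to $|y|\le\sigma/2$ and satisfies $|Q|\le C|e^{-\xi^2}|$ there. Cauchy's estimate on discs of radius $\lambda$ gives $|Q^{(j)}|\le C_j\lambda^{-j}|e^{-\xi^2}|$ for $|y|\le\sigma/4$. Define
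\[
\beta=\sum_{j=0}^{20}\frac{(-1)^j}{j!}Q^{(2j)}.
\]
Then $|\beta|\le C|e^{-\xi^2}|$ for $|y|\le\sigma/4$. Since $\ee(\sqrt2Z)^{2j}/(2j)!=1/j!$, Taylor's formula gives
\begin{equation}\label{inverse}
\phi_2\star\beta=Q+O(\lambda^{-42}e^{-\xi^2})\qquad\text{on }\rr .
\end{equation}
Let $\mu_\alpha$ put mass $2\pi(1+\beta(t))/\xi(t)$ at each $t$ with $\Phi(t)\in\alpha+2\pi\zz$. Then (i) holds.

\emph{Verification of (ii).} By Poisson summation,
\[
\phi\star\mu_\alpha(x)=\sum_{j\in\zz}\int\phi(x-t)(1+\beta(t))e^{ij(\Phi(t)-\alpha)}\dd t .
\]
For $j\ge1$, move the contour to $\im t=\xi(x)$. The terms with $j\le-1$ are the complex conjugates. On this contour the normal density gains a factor $e^{\xi(x)^2/2}$, and $|e^{i\Phi}|\le1/2$. By \eqref{slow}, the sum over $j\ge2$ is $O(e^{-3\xi(x)^2/2})$, and so is the part of the term $j=1$ that contains $\beta$. Thus
\[
\phi\star\mu_\alpha=1+2\re(e^{-i\alpha}G_1)+\phi\star\beta+O(e^{-3\xi^2/2}).
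\]
Here $G_1=O(e^{-\xi^2/2})$ and $\phi\star\beta=O(e^{-\xi^2})$. Expanding $\psi$ to second order,
\[
\psi(\phi\star\mu_\alpha)=2\re(e^{-i\alpha}G_1)+\phi\star\beta-\gamma|G_1|^2-\gamma\re(e^{-2i\alpha}G_1^2)+O(e^{-3\xi^2/2}).
\]
Convolve with $\phi$. The same contour shift shows that $\phi\star G_1^2=O(e^{-5\xi^2/2})$. By \eqref{inverse},
\[
U_{\mu_\alpha}=2\re(e^{-i\alpha}G_2)+(1-2\delta)\AAA+O(\lambda^{-42}e^{-\xi^2}).
\]
Since $\AAA$ has order $e^{-\xi^2}$, this is (ii).
\end{proof}

\subsection{Counting zeros}

Put $v=A^{3/5}$. All that matters about this choice is that $A^{1/2}\ll v\ll A^{2/3}$.

\begin{proposition}\label{count}
Fix $\eta\in(0,1)$ and $C_0>0$, and let $A$ be sufficiently large. Let $T$ be a set of at most $C_0A^2$ points such that $\supp\mu\subset T\subset I$ and $U\le e^{-A}$ on $T$. Then, for every $b\in[0,A-v]$, some gap between consecutive points of $T$ meets $[-b-v,-b+v]\cup[b-v,b+v]$ and has length greater than $(1-\eta)2\pi/\xi_b$.
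\end{proposition}

\begin{proof}
Take the objects of Lemma \ref{barrier}, and let $\alpha$ be uniform on $[0,2\pi)$. Call $t$ a \emph{dip} if $\Theta(t)\in\alpha+\pi+2\pi\zz$. Let $n_{\rm dip}$ be the number of open gaps of $T$ that contain a dip. Let $n_{\rm atom}$ be the number that contain an atom of $\mu_\alpha$. Write $\Delta_k$ for the increment of a function over the $k$th gap. Then
\begin{equation}\label{means}
2\pi\,\ee n_{\rm dip}=\sum_k\min(2\pi,\Delta_k\Theta),\qquad2\pi\,\ee n_{\rm atom}=\sum_k\min(2\pi,\Delta_k\Phi).
\end{equation}

Consider the event that no point of $T$ is an atom of $\mu_\alpha$ and that $1+\cos(\Theta(t)-\alpha)\ge4\delta$ for all $t\in T$. Its complement has probability $O(|T|\sqrt\delta)$. On this event, Lemma \ref{barrier}(ii) gives $U_{\mu_\alpha}\ge\delta\AAA>e^{-A}\ge U$ on $T$. At every dip in $I$, on the other hand, $U_{\mu_\alpha}<0\le U$. So $U-U_{\mu_\alpha}$ has at least $2n_{\rm dip}$ zeros. The positive part of $\mu-\mu_\alpha$ is carried by $T$, and the atoms of $\mu_\alpha$ split $T$ into $n_{\rm atom}+1$ groups. So $\mu-\mu_\alpha$ has at most $2(n_{\rm atom}+1)$ sign changes. Lemma \ref{compare} yields
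\[
n_{\rm dip}\le n_{\rm atom}+1 .
\]
Off the event we use $n_{\rm dip}\le|T|$, and $|T|^2\sqrt\delta=O(\lambda^{-8})$. Taking expectations and using \eqref{means},
\begin{equation}\label{average}
\sum_k\bigl\{\min(2\pi,\Delta_k\Theta)-\min(2\pi,\Delta_k\Phi)\bigr\}\le2\pi+o(1).
\end{equation}

By Lemma \ref{barrier}(iii), $\Delta_k\Theta=\Delta_k\Phi+r_k+e_k$, where $r_k\ge0$ is the integral of $\rho_b$ over the $k$th gap and $\sum_k|e_k|=o(1)$. Each term in \eqref{average} is therefore at least $-|e_k|$. If the gap has length at most $(1-\eta)2\pi/\xi_b$, then both increments are below $2\pi$, and the term equals $r_k+e_k$.

Suppose that every gap meeting the two windows were this short. Since $\pm A\in T$, these gaps cover the windows. Since $v/\sqrt A\to\infty$, the sum of their $r_k$ is at least $2(\pi+\eta)-o(1)$. This contradicts \eqref{average}.
\end{proof}

Proposition \ref{count} produces only one long gap. To control all gaps, we show that their lengths are monotone.

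\begin{lemma}\label{monotone}
With $m=\lceil K/2\rceil-1$, the sequence $h_2,\dots,h_m$ is strictly monotone whenever $m\ge4$.
\end{lemma}

\begin{proof}
Otherwise there is $k$ with $3\le k<K/2-1$ and $(h_{k-1}-h_k)(h_{k+1}-h_k)\ge0$. Put $h=h_k$. Let $\mu'$ be $\mu$ translated to the right by $h$, and let
\[
S(x)=U(x)-U_{\mu'}(x)=U(x)-U(x-h).
\]
Consider the points of $[-A+h,A]$ that are atoms of $\mu$ or of $\mu'$. Label $-A+h$ with a minus sign and $A$ with a plus sign. Call any other such point \emph{double} if it is an atom of both measures. Label each remaining point plus if it is an atom of $\mu$, and minus if it is an atom of $\mu'$.

By \eqref{kkt}, $S\le0$ at plus points, $S\ge0$ at minus points, and $S$ has a zero of multiplicity at least two at each double point. Let $n$ be the number of double points, and let $s$ be the number of alternations among the labels. After the double zeros are divided out, the quotient alternates weakly in sign at $s+1$ points, so it has at least $s$ zeros with multiplicity. Hence $S$ has at least $2n+s$ zeros.

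The measure $\mu-\mu'$ is positive to the left of $-A+h$ and negative to the right of $A$. Replacing its true signs at these two points by their labels cannot reduce the number of sign changes. That number is therefore at most $2+s+\sum_Be_B$. Here $B$ runs over the maximal blocks of consecutive double points, and $e_B$ is the number of additional sign changes created by $B$. The number $e_B$ is even and at most $|B|+1$. It is zero if $B$ is a single point between opposite labels. Lemma \ref{compare} gives
\begin{equation}\label{blocks}
\sum_B(2|B|-e_B)\le2 .
\end{equation}
Every term is nonnegative. A term is at least $2$ if $|B|\ge2$ or if $B$ is a single point between opposite labels. It is at least $4$ if $|B|\ge4$.

The point $\theta_{k+1}=\theta_k+h$ is double. If $h_{k-1}$ or $h_{k+1}$ equals $h$, its block has at least two points. If both are smaller than $h$, its neighbours are $\theta_{k-1}+h$ and $\theta_{k+2}$, labelled minus and plus. If both are larger, its neighbours are $\theta_k$ and $\theta_{k+1}+h$, labelled plus and minus. In every case its block contributes at least $2$ to \eqref{blocks}. By symmetry $h_{K-j}=h_j$ for all $j$, so the same holds for the block of $\theta_{K-k+1}$. If the two blocks coincide, that block has at least $K-2k+1\ge4$ points. Either way, the sum in \eqref{blocks} is at least $4$, which is a contradiction.
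\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{local}]
\emph{The gaps decrease.} Suppose that the sequence in Lemma \ref{monotone} were increasing. By \eqref{gapupper}, all gaps in $[-A,-A/2]$ except the first would then have length at most $C_1A^{-1/3}$, for an absolute constant $C_1$. Apply Proposition \ref{count} with $T=\supp\mu$ and $b=A-2v$. The window around $-b$ avoids the first gap, which is bounded. Also $\xi_b\le C_2(\eta A)^{1/3}$ for an absolute constant $C_2$ and large $A$. By symmetry, a small fixed $\eta$ gives a contradiction. This proves Theorem \ref{local}(iii).

\emph{Gaps away from the centre.} Fix $\eta\in(0,1)$. Let $k\ge2$ and $\theta_k\le-4v$, and take $b=|\theta_k|-2v$. Every gap that meets $[-b-v,-b+v]$ has index between $k$ and $m$, so its length is at most $h_k$. By symmetry and Proposition \ref{count},
\begin{equation}\label{gaplower}
h_k>2\pi(1-\eta)\bigl\{\tfrac32(\pi+\eta)(A-|\theta_k|+2\eta A+2v)\bigr\}^{-1/3}.
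\end{equation}
Since $\eta$ is arbitrary, \eqref{gapupper} and \eqref{gaplower} prove Theorem \ref{local}(i). Summing \eqref{gaplower} over the gaps and letting $\eta\to0$ shows that at most $(\kappa+o(1))A^{4/3}$ atoms lie outside $[-4v,4v]$.

\emph{The centre.} Suppose that $[-4v,4v]$ contains at least $300v^2$ atoms. They are zeros of $U$. Take $x\in[-4v,4v]$ and consider the disc of radius $24v$ about $x$. On this disc $|U|\le Ce^{288v^2}$, by \eqref{growth} and Lemma \ref{apriori}. Each of the zeros is within $8v$ of $x$, so Jensen's formula gives
\[
|U(x)|\le Ce^{288v^2}\,3^{-300v^2}\le e^{-A}.
\]
We may then apply Proposition \ref{count} with $b=0$ and $T=\supp\mu\cup(A^{-1}\zz\cap[-2v,2v])$. All gaps of $T$ that meet $[-v,v]$ have length at most $1/A$, which is a contradiction. So the centre contains $O(v^2)=o(A^{4/3})$ atoms. Together with \eqref{lower}, this proves Theorem \ref{main} for the first two losses. The Hellinger case follows by the rescaling noted in the Introduction.

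\emph{Flatness.} Proposition \ref{flat} and Lemma \ref{apriori} give $N=\int F=2A+O(1)$. The same proposition gives the upper bound in Theorem \ref{local}(ii). For the lower bound, suppose that $|g|\le e^{-M/2}$ on $[-A+D,A-D]$, where $M=(1+\tau)\Xi(D)^2$ and $\tau>0$ is fixed. Note that $M=o(A)$. Apply Lemma \ref{gap} at the midpoint of a gap containing $-A+D+5M$. This gap then has length at most $(1+o(1))2\pi/\sqrt M$, which contradicts part (i) for large $A$.
\end{proof}

\section{Discussion}

The constant $\kappa$ is the same for Kullback--Leibler and squared error loss because the function $\psi$ plays a small role. Its monotonicity gives Lemma \ref{compare}. Its curvature only alters the masses of the comparison measures, by exponentially small amounts.

The least favourable prior is asymptotically uniform as a measure, but its support is not. After rescaling to $[-1,1]$, the empirical distribution of the atoms converges to the density $\frac23(1-|t|)^{1/3}$, by Theorems \ref{main} and \ref{local}(i).

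We have not determined the second-order term of $K(A)$, nor the exact spacing within distance $o(A)$ of the centre. Two related problems are also outside our argument. One is the exact least favourable prior for estimating $f\in\FF_A$ from $n$ observations, which is a prior on mixing distributions. The other is the least favourable prior for estimating a bounded normal mean under quadratic loss \cite{bickel,cs}. There the optimality condition involves derivatives of the mixture density, and we do not know an analogue of Lemma \ref{compare}.

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{compare}]
Let $\varsigma$ be a nonzero signed measure with at most $s$ sign changes, whose mass on unit intervals grows at most polynomially. Then $\phi\star\varsigma(x)=\phi(x)\Lambda(x)$, where $\Lambda(x)=\int e^{xt}e^{-t^2/2}\dd\varsigma(t)$. We show by induction on $s$ that $\Lambda$ has at most $s$ real zeros with multiplicity.

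The claim is clear if $s=0$ or if $\varsigma$ is a point mass. Otherwise let $t_0$ be a boundary between two of the sign intervals of opposite sign. The derivative of $e^{-t_0x}\Lambda(x)$ is $e^{-t_0x}$ times the corresponding transform of $(t-t_0)\dd\varsigma(t)$. This measure is nonzero and has at most $s-1$ sign changes. Rolle's theorem completes the induction.

Applied to $\mu-\mu'$, this shows that $\phi\star\mu-\phi\star\mu'$ has at most $s$ sign changes. As $\psi$ is strictly increasing, so does $\psi(\phi\star\mu)-\psi(\phi\star\mu')$, which grows at most quadratically. A second application proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{apriori}]
Let $\theta\in\supp\mu$. Under squared error loss, $\phi_2\star\mu(\theta)=1$ by \eqref{kkt}. Under Kullback--Leibler loss, $\log F(x)+x^2/2$ is convex, so $\log F(\theta)\le U(\theta)+1/2=1/2$. In both cases $\mu([\theta-1,\theta+1])\le C$. Hence every unit interval has mass at most $C$, and $F\le C$.

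Since $\psi(t)\le t-1$, we have $U\le\phi_2\star\mu-1$. So $\phi_2\star\mu\ge1$ on $I$. With the mass bound, this gives $\mu([x-C,x+C])\ge c$ for $x\in I$. It follows that the gaps are bounded and that $F(x)\ge c\,\phi(C+\dist(x,I))$. This gives the bounds on $F$ and $L$.

The mass bound also gives $U(A+C_3)\le-1/2$ for a large constant $C_3$. Apply Jensen's formula on the disc of radius $2(2A+C_3)$ about $A+C_3$, using \eqref{growth}. It shows that $U$ has at most $CA^2$ zeros in $I$, so $K\le CA^2$.

Finally, suppose that $A$ is not an atom. By symmetry neither is $-A$, so the atoms account for $2K$ zeros of $U$. There is a further zero in $[A,A+C_3]$. But Lemma \ref{compare}, with $\mu'$ equal to Lebesgue measure and $U_{\mu'}=0$, allows only $2K$ zeros.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reproduce}]
We have the identity
\[
\pi^{-1/2}\,\overline{\phi_2(z)}\,e^{-y^2}=(2\pi)^{-1}e^{z^2/4}e^{-|z|^2/2}.
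\]
For an entire function $E$, integration in polar coordinates against $(2\pi)^{-1}e^{-|z|^2/2}$ sends $E$, $zE$ and $\bar zE$ to $E(0)$, $0$ and $2E'(0)$, provided the integrals converge absolutely. Take $E(z)=f(z+\theta)e^{z^2/4}$ and use $-iy=(\bar z-z)/2$. This gives
\[
f(\theta)=\pi^{-1/2}\iint f(z)\overline{\phi_2(z-\theta)}e^{-y^2}\dd x\dd y,
\]
and the same formula for $f'(\theta)$ with an additional factor $-iy$. Now integrate against $\nu$. Fubini's theorem applies because $\int|\phi_2(z-\theta)|\dd|\nu|(\theta)\le Ce^{y^2/4}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Vbound}]
The bound $|u(z)|\le Ce^{y^2/4}$ follows from $u=\phi_2\star\nu$ and Lemma \ref{apriori}. From $u=\phi\star g$ and \eqref{growth}, we get $V(x'+iy)\le Ce^{-M/2}$ for $|x'-x|\le M$.

Consider $u(\zeta)\exp\{-(\zeta-x)^2/M\}$ on the strip $\sqrt M\le\im\zeta\le2\sqrt M$. On the lower line it is bounded by $C$: use the second bound if $|\re\zeta-x|\le M$, and the first otherwise. On the upper line it is bounded by $Ce^M$. The three lines theorem gives $|u(x+iy)|\le C\exp(\sqrt M\,y-M)$ on the strip, which is the last claim for $y>0$. The case $y<0$ follows by conjugation.
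\end{proof}

\begin{proof}[Proof of Lemma \ref{weight}]
Fix $\rho$. Let $t$ have density proportional to $e^{-|t|}\phi_{R^2}(\rho-t)$, and let $X=(\rho-t)/R^2$. Then
\[
\frac{w(\rho+is)}{w(\rho)}=e^{s^2/(2R^2)}\,\ee e^{-isX},\qquad
\frac{w'(\rho+is)}{w(\rho)}=-e^{s^2/(2R^2)}\,\ee\bigl[(X+is/R^2)e^{-isX}\bigr].
\]
The mean $\ee X=-w'(\rho)/w(\rho)$ lies in $[-1,1]$, because $|(e^{-|t|})'|=e^{-|t|}$ almost everywhere. The function $w$ is log-concave on $\rr$, being a convolution of log-concave functions. Also $(\log w)''(\rho)=\operatorname{Var}X-R^{-2}$, so $\operatorname{Var}X\le R^{-2}$. With $\tau=s\,\ee X$, it follows that
\[
\re\{\epsilon w(\rho+is)-is\,w'(\rho+is)\}=w(\rho)\{\epsilon\cos\tau+\tau\sin\tau+O(1/R)\},
\]
uniformly in $\rho$, $|s|\le\pi$ and $\epsilon\le1$. For small $\epsilon$, the function $\epsilon\cos\tau+\tau\sin\tau$ has a positive minimum on $|\tau|\le\pi-\eta$. Now take $R$ large, and note that $w(\rho)\ge c\,e^{-|\rho|}$.
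\end{proof}

\begin{proof}[Proof of Lemma \ref{start}]
For $1\le D\le A$, let $\chi(x)=\min\{1,(A-|x|)_+/D\}$ and $E=\{A-D\le|x|\le A\}$. By \eqref{kkt},
\[
\int L\cdot\phi\star(\chi\nu)\dd x=\int\chi U\dd\nu=-\int\chi U\dd x\le0 .
\]
The function $\chi$ is $(1/D)$-Lipschitz and locally constant off $E$. Hence
\[
|\phi\star(\chi\nu)(x)-\chi(x)g(x)|\le CD^{-1}e^{-\dist(x,E)^2/4}.
\]
On $I$ we have $gL\ge cg^2$ and $|L|\le C|g|$. Therefore
\[
\int\chi g^2\le\frac CD\int|L(x)|e^{-\dist(x,E)^2/4}\dd x\le\frac CD\Bigl(1+\int_I|g(x)|e^{-\dist(x,E)^2/4}\dd x\Bigr).
\]
Since $g$ is bounded, the choice $D=1$ gives $\int_Ig^2\le C$. The Cauchy--Schwarz inequality then gives $\int\chi g^2\le CD^{-1/2}$ for every $D$. As $|g'|\le C$, it follows that $|g(x)|\le CD^{-1/6}$ for $|x|\le A-D-1$.
\end{proof}

\end{document}
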